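\documentclass[11pt]{amsart}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\usepackage{amssymb,amsmath,enumitem}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{introA}{Theorem \ref{T:lattices}}
\newtheorem*{introB}{Theorem \ref{T:profinite}}
\newtheorem*{introC}{Theorem \ref{T:criterion}}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\def\bC{\mathbb{C}} \def\bP{\mathbb{P}} \def\bQ{\mathbb{Q}}
\def\bR{\mathbb{R}} \def\bZ{\mathbb{Z}} \def\cO{\mathcal{O}}
\def\w{\omega} \def\ot{\otimes} \def\op{\oplus}
\def\ext{{\textstyle\bigwedge}}
\DeclareMathOperator{\rad}{rad} \DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Hom}{Hom} \DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Nilpotent K\"ahler groups and their completions}
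\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a lattice in a simply connected nilpotent Lie group.  We show that neither the Lie group, nor the profinite completion of $\Gamma$, determines whether $\Gamma$ is the fundamental group of a compact K\"ahler manifold.  We solve Serre's problem for the two-step nilpotent groups that have a large Heisenberg summand in each central direction.  This decides the question for every lattice in a certain Lie group of dimension $96$: a lattice is K\"ahler precisely when the norm of its discriminant is a square.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}

\section{Introduction}

\subsection{The setup}

A group is \emph{K\"ahler} if it is the fundamental group of a compact K\"ahler manifold.  It is \emph{projective} if it is the fundamental group of a smooth complex projective surface, and \emph{virtually K\"ahler} if it has a K\"ahler subgroup of finite index.

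Throughout, $\Gamma$ is a finitely generated, torsion-free nilpotent group of class two.  It has two standard completions.  One is the simply connected nilpotent Lie group $N_\Gamma$ in which $\Gamma$ is a lattice.  The other is the profinite completion $\widehat\Gamma$.  The commutator of $\Gamma$ is recorded by a space of alternating forms
\[
  \Omega \ \subset \ \ext^2 V^* \,,\qquad V \ = \ H_1(\Gamma,\bQ) \,,
\]
cf.~\S\ref{S:groups}.

\subsection{Goal and motivation}

Serre's problem is to decide which groups are projective, or K\"ahler \cite{ABCKT}.  A lattice in $\bR^n$ is K\"ahler if and only if $n$ is even.  A lattice in the Heisenberg group of dimension $2n+1$ is K\"ahler if and only if $n \ge 4$, by work of Campana \cite{Cam} and Carlson--Toledo \cite{CT}.  In both cases the answer is the same for all lattices in the Lie group.  Moreover, the usual tests are applied to the Lie algebra of $N_\Gamma$: it must be quadratically presented \cite{DGMS}, carry a real mixed Hodge structure \cite{Mor}, and satisfy positivity conditions \cite{CT}.

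So the first question in classifying nilpotent K\"ahler groups is whether one is classifying Lie groups: \emph{does $N_\Gamma$ determine whether $\Gamma$ is K\"ahler?}  Since $\widehat\Gamma$ is what the \'etale fundamental group sees, one may ask the same of $\widehat\Gamma$.  As far as we know both questions have been open.  Our goal is to answer them.

\subsection{The two completions}

Both answers are negative.  For the first question we have a complete classification.

\begin{introA}
There is a simply connected two-step nilpotent Lie group $N$ of dimension $96$ with the following properties.  Every lattice $\Gamma \subset N$ determines an imaginary quadratic field $F$ and a class $\delta \in F^*/(F^*)^2$, and every pair $(F,\delta)$ occurs.  If $\delta\bar\delta$ is a square in $\bQ$, then $\Gamma$ is projective.  Otherwise $\Gamma$ is not virtually K\"ahler.
\end{introA}

\noindent For example, a lattice with $F = \bQ(i)$ and $\delta = a+bi \in \bZ[i]$ is K\"ahler if and only if $a^2+b^2$ is a perfect square.

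\begin{introB}
There are two finitely generated, torsion-free nilpotent groups of class two with isomorphic profinite completions, such that one is projective and the other is not virtually K\"ahler.
\end{introB}

\subsection{Serre's problem in a stable range}

Given a basis $\w_1,\ldots,\w_r$ of $\Omega$, set
\begin{equation}\label{E:rho}
  P_j \ = \ \bigcap_{k \ne j} \rad \w_k \,,\qquad
  \rho_j \ = \ \rk \left( \w_j|_{P_j} \right) .
\end{equation}
Here $\rad\w = \{ v \in V \mid \w(v,\cdot)=0\}$, and $P_1 = V$ if $r=1$.  The integer $\rho_j$ measures the largest Heisenberg summand in the $j$-th central direction (Lemma \ref{L:split}).  Theorem \ref{T:lattices} is deduced from the following criterion.

\begin{introC}
Assume that $\Omega$ has a basis with every $\rho_j \ge 8$.  Then $\Gamma$ is projective if and only if it is virtually K\"ahler.  This holds if and only if $V$ can be identified with $H_1(A,\bQ)$, for a complex abelian variety $A$, in such a way that $\Omega \subset \mathrm{NS}(A) \ot \bQ$.
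\end{introC}

\noindent The criterion combines an obstruction (Theorem \ref{T:obstruction}) with a construction (Theorem \ref{T:construction}).  Each of these holds under weaker hypotheses, and the extra room is used in Theorem \ref{T:profinite}.  We do not solve Serre's problem for all two-step groups, and we do not know whether $N_\Gamma$ and $\widehat\Gamma$ \emph{together} determine the answer.

\begin{remark}[Related work of Sommese, Van de Ven, Campana, Carlson and Toledo]
The case $r=1$ of the construction goes back to examples of Sommese--Van de Ven \cite{SV}, whose fundamental groups were identified in \cite{Cam,CT}.  Applying the Lefschetz theorem to a variety with small boundary, in order to produce projective groups, is an idea of Toledo \cite{Tol}.  The use of Ueno's theorem in \S\ref{S:ueno} follows Campana \cite{Cam}, and the signature argument in \S\ref{S:signature} follows Carlson--Toledo \cite{CT}.  What we add is a way to iterate the construction with several forms, and the observation that Heisenberg summands force $\Omega$ to have type $(1,1)$.  These make the necessary and sufficient conditions agree.
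\end{remark}

\begin{remark}[Related work of Voisin, and of Claudon, H\"oring and Lin]
Voisin \cite{Voi} used the action of a number field to prevent a weight one Hodge structure from being polarizable, and so obtained K\"ahler manifolds that are not homotopy equivalent to projective ones.  We use the same mechanism in Lemma \ref{L:CM}.  Here it excludes all K\"ahler manifolds.  This is consistent with the theorem of Claudon--H\"oring--Lin that linear K\"ahler groups are projective \cite{CHL}, which we do not use.
\end{remark}

\begin{remark}[Related work of Grunewald, Scharlau and Aka]
Grunewald--Scharlau \cite{GS} used locally equivalent forms to obtain non-isomorphic two-step groups with the same finite quotients.  Aka \cite{Aka} changed the signature of a form, while keeping its localizations at the finite places, to show that property (T) is not profinite.  Both ideas enter \S\ref{S:profinite}.
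\end{remark}

\tableofcontents

\section{Review of two-step groups and complex tori}

Standard references are \cite[Chapter II]{Rag} for nilpotent lattices, and \cite{BL} for complex tori.  A subscript $\bR$ or $\bC$ indicates extension of scalars from $\bQ$.

\subsection{Groups and alternating forms} \label{S:groups}

\subsubsection{}
Let $Z \subset \Gamma$ be the subgroup of elements that have a nonzero power in $[\Gamma,\Gamma]$.  Then $\Gamma$ is a central extension
\[
  0 \ \to \ Z \ \to \ \Gamma \ \to \ \Lambda \ \to \ 0
\]
of free abelian groups, and $V = \Lambda \ot \bQ$.  Such extensions are classified by their commutators, via $H^2(\Lambda,Z) = \Hom(\ext^2\Lambda,Z)$.  Composition with the commutator embeds $\Hom(Z,\bQ)$ in $\ext^2V^*$, and $\Omega$ is the image.  The five-term exact sequence gives
\begin{equation}\label{E:cup}
  \Omega \ = \ \ker \left\{ \ext^2 H^1(\Gamma,\bQ) \to H^2(\Gamma,\bQ) \right\} .
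\end{equation}
The pair $(V,\Omega)$ is unchanged on passing to a subgroup of finite index.

\subsubsection{} \label{S:model}
Conversely, let $\w = (\w_1,\ldots,\w_r)$ be linearly independent integral alternating forms on a lattice $\Lambda$.  Let $\Gamma(\Lambda,\w)$ be the set $\Lambda \times \bZ^r$, with the product
\begin{equation}\label{E:law}
  (v,z)\cdot(v',z') \ = \ (v+v' \,,\ z+z'+\w(v,v')) \,.
\end{equation}
For this group $\Omega$ is the span of the $\w_j$.  The subgroups $n\Lambda \times n\bZ^r$ are normal and consist of $n$-th powers, so they are cofinal among subgroups of finite index.  Therefore the profinite completion is $(\Lambda\ot\widehat\bZ) \times \widehat\bZ{}^r$, with the product \eqref{E:law}.

Given independent alternating forms on a real vector space, the same formula defines a simply connected Lie group.  By Malcev's theorem, a lattice in this group gives a rational structure $V$ on the vector space for which the span of the forms is rational.  Every such rational structure comes from a lattice.

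\subsection{Complex structures}

A complex structure $J$ on $V_\bR$ is \emph{algebraic} if there is a rational alternating form $\psi$ with $\psi(Jv,Jw) = \psi(v,w)$, and $\psi(v,Jv)>0$ for $v \ne 0$.  Such a $\psi$ is a \emph{polarization}; it exists if and only if $V_\bR/\Lambda$ is an abelian variety.  A \emph{Hodge subspace} is a rational subspace $W \subset V$ with $J W_\bR = W_\bR$.  If $J$ is algebraic, then every Hodge subspace has a Hodge complement, and the structures induced on $W$ and $V/W$ are algebraic.

An \emph{isometry} is a linear automorphism of $V_\bR$ that fixes every $\w \in \Omega$.  We call $J$ \emph{compatible} if it is an isometry; equivalently, if $\Omega$ has type $(1,1)$.  In that case $\w(v,Jv)$ is a hermitian form on $(V_\bR,J)$.  Its signature $(p,q)$, counted in complex dimensions, is the \emph{signature of $\w$}.

\begin{lemma} \label{L:CM}
\begin{enumerate}[label=\emph{(\roman*)}]
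\item \label{i:quadratic}
If $\theta \in \End(V)$ and $\theta^2 = -m$ with $0<m \in \bQ$, then $J = \theta/\sqrt m$ is algebraic.
\item \label{i:field}
Let $E \subset \End(V)$ be a field containing the identity, and $J \in E_\bR$ an algebraic complex structure.  Then $J \in K_\bR$ for a CM subfield $K \subset E$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $s_0$ be a rational, positive definite symmetric form, and set $s(v,w) = s_0(v,w) + s_0(\theta v,\theta w)/m$.  Then $s$ is rational and $J$--invariant, and $\psi(v,w) = s(\theta v,w)$ is a polarization.

(ii) Let $a \mapsto a^\dagger$ be the adjoint with respect to a polarization $\psi$, and set $K = E \cap E^\dagger$.  This is a subfield preserved by $\dagger$.  Since $J^\dagger = -J$, we have $J \in E_\bR \cap E_\bR^\dagger = K_\bR$.  Elements of $K$ commute with $J$.  So on $K$ the involution $\dagger$ is also the adjoint for the inner product $\psi(\cdot,J\cdot)$.  It follows that $\sigma(a^\dagger) = \overline{\sigma(a)}$ for every embedding $\sigma : K \to \bC$.  Thus $K$ is totally real or CM, and $J^2=-1$ excludes the first case.
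\end{proof}

\subsection{Heisenberg summands}

Fix a basis $\w_1,\ldots,\w_r$ of $\Omega$, and recall \eqref{E:rho}.

\begin{lemma} \label{L:split}
Let $W_j \subset P_j$ be a complement to the radical of $\w_j|_{P_j}$, so that $\dim W_j = \rho_j$.  Set $U = \{ v \in V \mid \w_j(v,W_j) = 0 \hbox{ for all } j\}$.  Then
\begin{equation}\label{E:split}
  V \ = \ U \op W_1 \op \cdots \op W_r \,.
\end{equation}
The summands are orthogonal for every $\w \in \Omega$, and
\begin{equation}\label{E:rank}
  \rk \w \ = \ \rk(\w|_U) \,+\, \sum_{c_j \ne 0} \rho_j
  \qquad\hbox{for}\quad \w = \sum c_j\w_j \in \Omega_\bR \,.
\end{equation}
\end{lemma}

\begin{proof}
The form $\w_j$ is nondegenerate on $W_j$; let $\pi_j : V \to W_j$ be the $\w_j$--orthogonal projection.  For $k \ne j$ we have $W_k \subset \rad\w_j$, and so $\pi_j(W_k)=0$.  Since $U = \bigcap \ker\pi_j$, this gives \eqref{E:split}.  The same inclusions give the orthogonality and \eqref{E:rank}.
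\end{proof}

\section{From K\"ahler manifolds to abelian varieties}

Let $X$ be a compact K\"ahler manifold of dimension $n$, with K\"ahler form $\kappa$ and $\pi_1(X) = \Gamma$.  Let $J$ be the complex structure on $V_\bR = H_1(X,\bR)$ that defines the Albanese torus $A$.  The map $H^2(\Gamma,\bQ) \to H^2(X,\bQ)$ is injective.  So \eqref{E:cup} identifies $\Omega$ with the kernel of $H^2(A,\bQ) \to H^2(X,\bQ)$.  In particular, $\Omega$ is a Hodge substructure: the circle group $\{e^{tJ}\}$ preserves $\Omega_\bR$.  It follows that
\[
  R \ = \ \bigcap_{\w\in\Omega} \rad \w
\]
is a Hodge subspace.

\begin{theorem} \label{T:obstruction}
\begin{enumerate}[label=\emph{(\alph*)}]
\item \label{i:alg}
The complex structure induced by $J$ on $(V/R)_\bR$ is algebraic.
\item \label{i:11}
If $\Omega$ has a basis with $\rho_j > 0$ for all $j \ge 2$, then $J$ is compatible.
\item \label{i:sig}
If $J$ is compatible, then every nonzero $\w \in \Omega$ has signature $(p,q)$ with $p,q \ge 2$.
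\end{enumerate}
\end{theorem}

\noindent The three parts are proved in \S\S\ref{S:ueno}--\ref{S:signature}.

\subsection{The stabilizer of the Albanese image} \label{S:ueno}

Let $\alpha : X \to A$ be the Albanese map, $Y = \alpha(X)$, and $d = \dim Y \ge 1$.  Let $B$ be the identity component of the stabilizer of $Y$ in $A$.  Ueno's theorem \cite[Theorem 10.9]{Uen} says that $Y/B$ is a projective variety of general type.  Since $Y/B$ generates $A/B$, the latter is an abelian variety.  So it suffices to show that $H_1(B,\bR) \subset R_\bR$.

Identify $H_\bullet(A,\bR)$ with $\ext^\bullet V_\bR$.  The Pontryagin product becomes the wedge product, and the cap product becomes contraction.  Let $\kappa_A$ be a K\"ahler form on $A$.  The class $\alpha_*(\kappa^{n-d} \cap [X])$ comes from $H_{2d}(Y,\bR)$, and pairs positively with $\kappa_A^d$.  So it is a positive multiple of $[Y]$, and the projection formula gives
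\[
  \w \cap [Y] \ = \ 0 \qquad\hbox{for all}\quad \w \in \Omega \,.
\]
Let $v \in H_1(B,\bR)$.  Then $v \wedge [Y]$ comes from $H_{2d+1}(Y,\bR) = 0$.  Setting $\xi = \w(v,\cdot)$, we obtain
\[
  0 \ = \ \w \cap (v \wedge [Y]) \ = \ v \wedge (\w \cap [Y]) \,\pm\, \xi \cap [Y]
  \ = \ \pm\, \xi \cap [Y] \,.
\]
Write $\xi = \beta + \bar\beta$, with $\beta$ a holomorphic $1$--form on $A$.  Then
\[
  \int_Y i\,\beta \wedge \bar\beta \wedge \kappa_A^{d-1} \ = \
  \int_Y i\,\xi \wedge \bar\beta \wedge \kappa_A^{d-1} \ = \ 0 \,.
\]
Thus $\alpha^*\beta = 0$, and so $\beta = 0$.  That is, $v \in \rad\w$.  This proves (a).

\subsection{The Hodge type of $\Omega$}

Fix a decomposition \eqref{E:split}, and write
\[
  (e^{tJ})^* \w_k \ = \ \sum_j c_{jk}(t)\,\w_j \,.
\]
The rank of this form does not depend on $t$.  For small $t$ we have $c_{kk}(t) \ne 0$, and the rank of the restriction to $U_\bR$ is at least that of $\w_k|_U$.  So \eqref{E:rank} forces $c_{jk}(t) = 0$ whenever $j \ne k$ and $j \ge 2$.  The matrix $(c_{jk}(t))$ is therefore triangular, and its derivative at $t=0$ has real eigenvalues.  This derivative generates a representation of the circle, so it is semisimple with imaginary eigenvalues.  Hence it is zero, and $J = e^{\pi J/2}$ fixes $\Omega$.  This proves (b).

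\subsection{Signatures} \label{S:signature}

Replacing $\w$ with $-\w$ if necessary, we may write
\[
  \w \ = \ i \sum_{a=1}^p \alpha_a \wedge \bar\alpha_a \,-\, i \sum_{b=1}^q \beta_b \wedge \bar\beta_b \,,
  \qquad p \ge q \,,\quad p \ge 1 \,,
\]
with the $\alpha_a,\beta_b$ linearly independent holomorphic $1$--forms.  This $2$--form is exact on $X$.  If $q=0$, then $\int_X \w \wedge \kappa^{n-1} > 0$, a contradiction.

Suppose $q=1$.  We claim that $\alpha_1 \wedge \beta_1$ vanishes on $X$.  This is clear if $n=1$.  If $n \ge 2$, it follows from
\[
  0 \ = \ \int_X \w \wedge i\beta_1\wedge\bar\beta_1 \wedge \kappa^{n-2}
  \ = \ \sum_a \int_X (\alpha_a \wedge \beta_1) \wedge \overline{(\alpha_a \wedge\beta_1)} \wedge \kappa^{n-2} \,,
\]
since each integrand on the right is nonnegative.  So $\alpha_1 \wedge \beta_1$ is a nonzero element of $\Omega_\bC$ of type $(2,0)$, contradicting compatibility.  This proves (c). \hfill\qed

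\section{From abelian varieties to projective surfaces}

\begin{theorem} \label{T:construction}
Let $J$ be an algebraic, compatible complex structure on $V_\bR$, and $\w_1,\ldots,\w_r$ a basis of $\Omega$.  Set $R_0 = V$ and $R_j = \rad\w_1 \cap\cdots\cap \rad\w_j$.  Assume that for each $j$ there are $\w_j$--orthogonal Hodge subspaces
\[
  W_j^+ ,\, W_j^- \ \subset \ R_{j-1} \,,\qquad \dim_\bQ W_j^\pm \ \ge \ 4 \,,
\]
such that $\pm\w_j$ restricts to a polarization of $W_j^\pm$.  Then $\Gamma$ is projective.
\end{theorem}

\noindent We realize the central extension one form at a time, in \S\S\ref{S:step1}--\ref{S:step3}.

\subsection{Proof of Theorem \ref{T:construction}.  Step 1: a $\bC^*$--bundle with small boundary} \label{S:step1}

We need the following Lefschetz theorem \cite[Part II, \S1.2]{GM}.  \emph{Let $T$ be a smooth, connected, quasi-projective variety, $g : T \to \bP^N$ a morphism with finite fibres, and $H \subset \bP^N$ a general linear subspace of codimension $c$.  Then $\pi_k(g^{-1}(H)) \to \pi_k(T)$ is bijective for $k < \dim T - c$.}

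\begin{lemma} \label{L:lefschetz}
Let $X$ be a smooth, connected projective variety of dimension $n$, and $f^\pm : X \to \bP^{N_\pm}$ morphisms such that $(f^+,f^-)$ is finite and $\dim f^\pm(X) \le n-2$.  Let $T \to X$ be the complement of the zero section in $(f^+)^*\cO(1) \ot (f^-)^*\cO(-1)$.  Then $T$ contains a smooth, connected projective surface $S$ with $\pi_1(S) \simeq \pi_1(T)$, via the inclusion.  The projection $S \to X$ is finite.
\end{lemma}

\begin{proof}
Regard $\bP^{N_+}$ and $\bP^{N_-}$ as disjoint linear subspaces of $\bP = \bP^{N_++N_-+1}$, and let $\bP^\circ$ be the complement of their union.  The map $[u:v] \mapsto ([u],[v])$ exhibits $\bP^\circ$ as the $\bC^*$--bundle of $\cO(1,-1)$ over $\bP^{N_+} \times \bP^{N_-}$.  So $T$ is the pull-back of $\bP^\circ$ by $(f^+,f^-)$, and the projection $g : T \to \bP^\circ$ is finite.

The image $g(T)$ is closed in $\bP^\circ$, and lies in the join of $f^+(X)$ and $f^-(X)$.  Hence
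\[
  \overline{g(T)} \,-\, g(T) \ \subset \ f^+(X) \,\cup\, f^-(X) \,.
\]
A general linear subspace $H \subset \bP$ of codimension $n-1$ misses the right-hand side.  So $H \cap g(T)$ is closed in $\bP$, and $S = g^{-1}(H)$ is projective.  Since $\dim T = n+1$, Bertini's theorem shows that $S$ is a smooth surface.  The Lefschetz theorem gives the assertions on $\pi_0$ and $\pi_1$.  Finally, $S \to X$ is proper and affine, hence finite.
\end{proof}

\subsection{Proof of Theorem \ref{T:construction}.  Step 2: writing $\w_j$ as a difference} \label{S:step2}

Each $R_j$ is a Hodge subspace.  Let $\Lambda_j$ be the image of $\Lambda$ in $V_j = V/R_j$, and $A_j$ the abelian variety $(V_j)_\bR/\Lambda_j$.  The maps $A_j \to A_{j-1}$ are surjective with connected kernels, and $A_0$ is a point.  The forms $\w_1,\ldots,\w_j$ descend to $V_j$.

Since $\w_j$ is nondegenerate on $W_j^+ \op W_j^-$, this space injects into $V_j$, and there is an $\w_j$--orthogonal decomposition into Hodge subspaces
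\[
  V_j \ = \ C_j \op W_j^+ \op W_j^- \,.
\]
Let $B_j^\pm \subset A_j$ be the abelian subvarieties defined by $W_j^\pm$.  They have dimension at least two, meet in a finite set, and lie in the kernel of $A_j \to A_{j-1}$.

Choose a polarization $\psi_j$ of $C_j$ so large that $\psi_j + \w_j|_{C_j}$ is also a polarization.  Define forms on $V_j$ by
\[
  \w_j^+ \ = \ (\psi_j + \w_j|_{C_j}) \op \w_j|_{W_j^+} \op 0 \,,\qquad
  \w_j^- \ = \ \psi_j \op 0 \op (-\w_j|_{W_j^-}) \,.
\]
Then $\w_j = \w_j^+ - \w_j^-$, and $\w_j^\pm$ is the pull-back of a polarization of $A_j/B_j^\mp$.  Fix a positive integer $m$, so divisible that for every $j$:
\begin{enumerate}[label=(\roman*)]
\item the form $m\w_j^\pm$ is the Riemann form of a very ample line bundle on $A_j/B_j^\mp$; and
\item the form $m\w_j$ lies in $\Hom(Z,\bZ) \subset \Omega$.
\end{enumerate}
Let $\Gamma_j$ be the central extension of $\Lambda_j$ by $\bZ^j$ with commutator $(m\w_1,\ldots,m\w_j)$.

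\subsection{Proof of Theorem \ref{T:construction}.  Step 3: the induction} \label{S:step3}

We claim that there is a smooth, connected projective variety $X_j$, with a finite morphism $X_j \to A_j$, such that $\pi_1(X_j) \to \pi_1(A_j)$ is the extension $\Gamma_j \to \Lambda_j$.  Take $X_0$ to be a point.  Given $X_{j-1}$, set
\[
  X' \ = \ X_{j-1} \times_{A_{j-1}} A_j \,.
\]
This is smooth, connected and finite over $A_j$.  As $A_j \to A_{j-1}$ is topologically a trivial torus bundle,
\[
  \pi_1(X') \ = \ \Gamma_{j-1} \times_{\Lambda_{j-1}} \Lambda_j \,.
\]

Let $f^\pm$ be the composition $X' \to A_j \to A_j/B_j^\mp \hookrightarrow \bP^{N_\pm}$, where the embedding is given by (i).  The map $(f^+,f^-)$ is finite, because $B_j^+ \cap B_j^-$ is finite.  The group $B_j^\mp$ acts freely on $X'$ by translation in the second factor, and $f^\pm$ is constant on its orbits.  So $\dim f^\pm(X') \le \dim X' - 2$.  Lemma \ref{L:lefschetz} yields a $\bC^*$--bundle $T \to X'$ and a surface $X_j \subset T$, finite over $A_j$, with $\pi_1(X_j) = \pi_1(T)$.

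The bundle $T$ is pulled back from a $\bC^*$--bundle $T_j \to A_j$ with Riemann form $m\w_j$.  The group $\pi_1(T_j)$ is the central extension of $\Lambda_j$ by $\bZ$ with commutator $m\w_j$, for a suitable generator of $\bZ$.  The boundary map $\pi_2(X') \to \pi_1(\bC^*)$ factors through $\pi_2(A_j) = 0$.  Comparing the two homotopy sequences, we find
\[
  \pi_1(T) \ = \ \pi_1(X') \times_{\Lambda_j} \pi_1(T_j) \ = \ \Gamma_j \,.
\]
This proves the claim.

Now let $A = V_\bR/\Lambda$.  The fundamental group $\Gamma'$ of $X_r \times_{A_r} A$ is the central extension of $\Lambda$ by $\bZ^r$ with commutator $(m\w_1,\ldots,m\w_r)$.  Cutting down to a surface by general hyperplanes, we see that $\Gamma'$ is projective.  By (ii), the $m\w_j$ define an injection $Z \to \bZ^r$ with finite cokernel.  The push-out of $\Gamma$ along it has the same commutator as $\Gamma'$, and so is isomorphic to $\Gamma'$.  Thus $\Gamma$ has finite index in $\Gamma'$, and is the fundamental group of a finite \'etale cover of the surface. \hfill\qed

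\subsection{The criterion}

\begin{theorem} \label{T:criterion}
Assume that $\Omega$ has a basis with $\rho_j \ge 8$ for all $j$.  The following are equivalent.
\begin{enumerate}[label=\emph{(\roman*)}]
\item The group $\Gamma$ is projective.
\item The group $\Gamma$ is virtually K\"ahler.
\item There is an algebraic, compatible complex structure on $V_\bR$.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (i) implies (ii).  Assume (ii).  Apply Theorem \ref{T:obstruction} to a K\"ahler subgroup of finite index.  We obtain a compatible $J$ that is algebraic on $V/R$, and $R$ has even dimension.  Choose a rational splitting $V \simeq (V/R) \op R$.  Keep the complex structure on $V/R$, and put any algebraic one on $R$.  This gives (iii).

Assume (iii).  Both $P_j$ and the radical of $\w_j|_{P_j}$ are Hodge subspaces.  So we may take the $W_j$ of Lemma \ref{L:split} to be Hodge subspaces, and then $U$ is one as well.  We keep $J$ on $U$, and redefine it on $W_j$.  Choose a rational basis $\{e_a,f_a\}$, $1 \le a \le \rho_j/2$, that is symplectic for $\w_j$, and set
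\begin{equation}\label{E:JW}
  J e_a \,=\, \epsilon_a f_a \,,\quad J f_a \,=\, -\epsilon_a e_a \,,\qquad
  \epsilon_1 = \epsilon_2 = 1 \,,\quad \epsilon_a = -1 \ \hbox{ for } a \ge 3 \,.
\end{equation}
The new $J$ is compatible.  It is algebraic by Lemma \ref{L:CM}(i).  Let $W_j^\pm$ be the span of the $e_a,f_a$ with $\epsilon_a = \pm1$.  Since $W_j \subset P_j \subset R_{j-1}$ and $\rho_j \ge 8$, Theorem \ref{T:construction} gives (i).
\end{proof}

\begin{remark}
The bound $8$ is sharp.  A lattice in the Heisenberg group of dimension $7$ has $\rho_1 = 6$ and satisfies (iii), but is not K\"ahler by Theorem \ref{T:obstruction}.
\end{remark}

\section{Lattices versus Lie groups} \label{S:lattices}

Let $\times$ be the complex bilinear cross product on $\bC^3$.  Regard $U_\bR = \bC^3 \op \bC^3$ as a real vector space, with the $\bC^3$--valued alternating form
\[
  b\big((x,y),(x',y')\big) \ = \ x \times x' \,+\, y \times y' \,.
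\]
Let $b_1,\ldots,b_6$ be the real and imaginary parts of the three coordinates of $b$.  For $1 \le j \le 6$, let $(W_{j,\bR},\eta_j)$ be a real symplectic vector space of dimension $6+2j$.  Set
\[
  V_\bR \ = \ U_\bR \op W_{1,\bR} \op\cdots\op W_{6,\bR} \,,\qquad
  \w_j \ = \ b_j + \eta_j \,.
\]
Let $N = V_\bR \times \bR^6$ be the Lie group defined by \eqref{E:law}.  Its dimension is $12+78+6 = 96$.  No rational structure is fixed at this point.

\begin{theorem} \label{T:lattices}
Every lattice $\Gamma \subset N$ determines an imaginary quadratic field $F$ and a class $\delta \in F^*/(F^*)^2$.  The pair $(F,\delta)$, up to isomorphism, is a commensurability invariant, and every pair occurs.  If $\delta\bar\delta$ is a square in $\bQ$, then $\Gamma$ is projective.  Otherwise $\Gamma$ is not virtually K\"ahler.
\end{theorem}

\noindent Taking $F = \bQ(\sqrt{-p})$ with $p$ prime, and $\delta = 1$ or $\delta = \sqrt{-p}$, we deduce

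\begin{corollary}
The group $N$ contains infinitely many commensurability classes of projective lattices, and infinitely many commensurability classes with no K\"ahler member.
\end{corollary}

\subsection{Proof of Theorem \ref{T:lattices}.  Step 1: the isometries}

Write $\w = (\w_1,\ldots,\w_6)$, and define $J_0(x,y) = (-y,x)$ on $U_\bR$.

\begin{lemma} \label{L:rank1}
A vector $v \in V_\bR \ot_\bR \bC$ lies in one of the $W_{j,\bR} \ot_\bR \bC$ if and only if the $\bC^6$--valued linear map $\w(v,\cdot)$ has rank at most one.
\end{lemma}

\begin{proof}
The image of $\w(v,\cdot)$ is the sum of the images given by the components of $v$.  A nonzero component in $W_j$ contributes the $j$-th coordinate axis.  The complexification of $(U_\bR,b)$ is the direct sum of two copies of $(\bC^3\op\bC^3,b)$, with values in two copies of $\bC^3$.  If $x \ne 0$, then $x \times \bC^3$ is a plane.  So a nonzero component in $U$ contributes a subspace of dimension at least two.
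\end{proof}

\begin{lemma} \label{L:isom}
The group of isometries of $V_\bR$ is $\mathrm{O}_2(\bC) \times \prod_j \mathrm{Sp}(W_{j,\bR})$, where $\mathrm{O}_2(\bC)$ acts on $U_\bR = \bC^3 \ot_\bC \bC^2$ through the second factor.  In particular, the center of its Lie algebra is $\bC J_0$, and every compatible complex structure restricts to $\pm J_0$ on $U_\bR$.
\end{lemma}

\begin{proof}
Let $g$ be an isometry.  By Lemma \ref{L:rank1} it permutes the $W_{j,\bR}$.  These have distinct dimensions, so $g$ preserves each of them, and preserves the orthogonal complement $U_\bR$ of their sum.  For $v,w \in U_\bR$,
\[
  b(g(iv),gw) \ = \ i\,b(v,w) \ = \ b(i\,gv,gw) \,.
\]
Since $b$ is nondegenerate, $g$ is complex linear on $U_\bR$.

For $0 \ne \xi \in \bC^3$, the form $\xi \cdot b = \det(\xi,x,x') + \det(\xi,y,y')$ has radical $\xi \ot \bC^2$.  So $g(\xi\ot u) = \xi \ot g_\xi u$ for some $g_\xi \in \mathrm{GL}_2(\bC)$.  If $\xi,\xi'$ are independent, linearity gives $g_\xi = g_{\xi+\xi'} = g_{\xi'}$.  Hence $g = 1 \ot g_0$ on $U_\bR$.  Since $b(\xi\ot u,\xi'\ot u') = (u \cdot u')\,\xi \times \xi'$, such a map preserves $b$ if and only if $g_0 \in \mathrm{O}_2(\bC)$.  If in addition $g_0^2 = -1$, then $g_0$ is skew-symmetric, and $1 \ot g_0 = \pm J_0$.
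\end{proof}

\subsection{Proof of Theorem \ref{T:lattices}.  Step 2: the discriminant}

Let $\Gamma \subset N$ be a lattice, with rational structure $(V,\Omega)$.  The set described in Lemma \ref{L:rank1} is stable under the action of $\mathrm{Aut}(\bC)$ on $V \ot \bC$.  Since the $W_j$ have distinct dimensions, each of them is stable, and so is defined over $\bQ$.  Then $U$ is defined over $\bQ$ as well.  So is the line $\bR\w_j$, because it consists of the forms in $\Omega_\bR$ that vanish on $W_k$ for all $k \ne j$.  Thus suitable real multiples of the $\w_j$ form a basis of $\Omega$, with $\rho_j \ge \dim W_j \ge 8$.

Each $W_j$ carries an algebraic complex structure preserving $\eta_j$, for instance \eqref{E:JW}.  So Theorem \ref{T:criterion} and Lemma \ref{L:isom} yield:
\begin{equation}\label{E:dichotomy}
  \begin{array}{l}
  \Gamma \hbox{ is projective if } J_0 \hbox{ is algebraic on } U \,, \\
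  \hbox{and is not virtually K\"ahler otherwise.}
  \end{array}
\end{equation}

The Lie algebra of the isometry group is defined over $\bQ$, and hence so is its center $\bC J_0$.  Choose a nonzero $\theta \in \bC J_0 \cap \End(U)$, and set
\[
  F \ = \ \{ \tau \in \bC \mid \tau U \subset U \} \,,\qquad \delta \ = \ -\theta^2 \ \in \ F^* \,.
\]
Since $\theta$ is invertible, $F\theta = \bC J_0 \cap \End(U)$.  So the $\bQ$--algebra $F$ satisfies $F_\bR = \bC$; that is, $F$ is an imaginary quadratic field.  Another choice of $\theta$ multiplies $\delta$ by a square.  The field $F$ consists of the ratios $\theta'\theta^{-1} \in \End(U)$, with $\theta'$ a rational point of the center.  So $(F,\delta)$ depends only on $(V,\Omega)$, and is a commensurability invariant.

To see that every pair occurs, let $F = \bQ(\sqrt{-D})$ and $\delta \in F^*$ be given.  Take
\[
  U \ = \ F^3 \,\op\, \sqrt\delta\, F^3 \,.
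\]
Then $b(U,U) \subset F^3$, so each $b_j$ takes values in either $\bQ$ or $\sqrt D\,\bQ$.  By rescaling a symplectic basis, choose a rational structure on $W_{j,\bR}$ for which $\eta_j$ takes values in the same line.  Then $\Omega_\bR$ is rational, and \S\ref{S:model} provides a lattice.  It has invariant $(F,\delta)$, because $\theta = \sqrt\delta\,J_0$ preserves $U$.

\subsection{Proof of Theorem \ref{T:lattices}.  Step 3: polarizations}

By \eqref{E:dichotomy}, it remains to show that $J_0$ is algebraic if and only if $|\delta| \in \bQ$.

Assume $|\delta| \in \bQ$.  Then $\delta = m u^2$ with $0 < m \in \bQ$ and $u \in F$.  If $\delta$ is not a negative rational number, this follows from
\[
  (\delta + |\delta|)^2 \ = \ (\delta + \bar\delta + 2|\delta|)\,\delta \,;
\]
otherwise take $u = \sqrt{-D}$.  Now $u^{-1}\theta$ is rational, lies in $\bC J_0$, and has square $-m$.  So it equals $\pm\sqrt m\,J_0$, and $J_0$ is algebraic by Lemma \ref{L:CM}(i).

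Assume $|\delta| \notin \bQ$.  Then $-\delta$ is not a square in $F$, and $E = F[\theta] \subset \End(U)$ is a quartic field.  We have $J_0 \in E_\bR$ and $J_0 \notin F_\bR$.  Suppose that $J_0$ is algebraic.  Lemma \ref{L:CM}(ii) gives a CM subfield $K \subset E$ that is not contained in $F$.  Then $E = KF$ is a compositum of CM fields, and so is CM.  If $\bQ(\sqrt m)$ is its real quadratic subfield, then $E = F(\sqrt m)$.  Hence $-\delta = mu^2$ for some $u \in F$, and $|\delta| = m\,u\bar u$ is rational.  This is a contradiction. \hfill\qed

\section{Lattices versus profinite completions} \label{S:profinite}

\begin{theorem} \label{T:profinite}
There exist finitely generated, torsion-free nilpotent groups $\Gamma_+$ and $\Gamma_-$ of class two, with $\widehat\Gamma_+ \simeq \widehat\Gamma_-$, such that $\Gamma_+$ is projective and $\Gamma_-$ is not virtually K\"ahler.
\end{theorem}

\noindent The idea is to leave one form $\w_1$ without a Heisenberg summand.  Algebraicity then determines the signature of $\w_1$, up to order.  We change that signature without changing anything at the finite places.

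\subsection{Proof of Theorem \ref{T:profinite}.  Step 1: the two groups}

The polynomial $t^5 - 4t + 2$ is irreducible and has exactly three real roots.  In this section $F$ denotes the quintic field that it defines.  Set $E = F(i)$, and let $z \mapsto \bar z$ be the nontrivial automorphism of $E/F$.

The hermitian $2\times2$ matrices over $E$ form a $\bQ$--vector space of dimension $20$.  Choose a basis $M_1,\ldots,M_{20}$, with entries in $\cO_E$ and $M_1 = \mathrm{diag}(1,0)$.  Let
\[
  V \ = \ U \op W_2 \op\cdots\op W_{20} \,,\qquad U = E^2 \,,\quad W_j = \bQ^8 \,.
\]
Let $\eta_j$ be the standard symplectic form on $W_j$, and set $\eta_1 = 0$.  For $a \in F^*$, define alternating forms $\w^a = (\w^a_1,\ldots,\w^a_{20})$ on $V$ by
\[
  \w_j^a \ = \ b_j^a + \eta_j \,,\qquad
  b_j^a(x,y) \ = \ \Tr_{E/\bQ}\left( i\,a\,\bar y^{\,t} M_j\, x \right)
  \quad\hbox{for } x,y \in U \,.
\]
They are linearly independent.  Multiplication by $i$ preserves every $b_j^a$.  If $x = (u+iv,\,x_2)$ with $u,v \in F$, then
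\begin{equation}\label{E:trace}
  b_1^a(x,ix) \ = \ 2\Tr_{F/\bQ}(au^2) \,+\, 2\Tr_{F/\bQ}(av^2) \,.
\end{equation}
Suppose that $a$ is positive at $n_+$ real places of $F$, and negative at $n_-$.  The complex place contributes a hyperbolic plane, so the quadratic form $\Tr_{F/\bQ}(au^2)$ has signature $(n_++1,\,n_-+1)$.  By \eqref{E:trace}, this is also the signature of $b_1^a$ for the complex structure $i$.

Global class field theory \cite{Tat} gives an exact sequence
\[
  F^* \ \longrightarrow \ \bigoplus_v F_v^*/\mathrm{N}\big((E\ot_F F_v)^*\big) \ \longrightarrow \ \bZ/2\bZ \,.
\]
The sum is over all places of $F$.  Each summand has order one or two, and the last map is injective on each summand.  The real places give summands of order two.  So we may fix $a \in F^*$ that is a local norm at every finite place, and has $(n_+,n_-) = (1,2)$.  After multiplying by the square of an integer, $a \in \cO_F$.

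For every prime $p$, choose $c_p \in (E \ot \bQ_p)^*$ with $c_p\bar c_p = a$.  Units are norms of units in unramified extensions, so we may take $c_p$ to be a unit for almost all $p$.  Let $\mathfrak c$ be the fractional ideal of $E$ that is generated at each $p$ by $c_p$.  Define lattices in $V$ by
\[
  \Lambda_+ \ = \ \cO_E \op \cO_E \op (\bZ^8)^{19} \,,\qquad
  \Lambda_- \ = \ \mathfrak c \op \mathfrak c \op (\bZ^8)^{19} \,.
\]
The forms $\w^a$ are integral on $\Lambda_+$.  Since $b_j^1(c_px,c_py) = b_j^a(x,y)$, multiplication by $c_p$ on $U$ gives an isomorphism
\[
  (\Lambda_+ \ot \bZ_p \,,\, \w^a) \ \simeq \ (\Lambda_- \ot \bZ_p \,,\, \w^1)
\]
for every $p$.  In particular, the forms $\w^1$ are integral on $\Lambda_-$.  By \S\ref{S:model}, the groups
\[
  \Gamma_+ \ = \ \Gamma(\Lambda_+,\w^a) \quad\hbox{and}\quad
  \Gamma_- \ = \ \Gamma(\Lambda_-,\w^1)
\]
have isomorphic profinite completions.

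\subsection{Proof of Theorem \ref{T:profinite}.  Step 2: $\Gamma_+$ is projective}

Let $J$ be multiplication by $i$ on $U$, and the structure \eqref{E:JW} on each $W_j$.  It is compatible, and is algebraic by Lemma \ref{L:CM}(i).  For $j \ge 2$, take $W_j^\pm \subset W_j$ as in the proof of Theorem \ref{T:criterion}.

The rational quadratic form $\Tr_{F/\bQ}(au^2)$ has signature $(2,3)$.  Diagonalizing it gives an orthogonal decomposition $F = F^+ \op F^-$ into a positive and a negative definite subspace.  Let $W_1^\pm = (F^\pm \op iF^\pm) \op 0 \subset U$.  These are $\w_1^a$--orthogonal Hodge subspaces of dimensions $4$ and $6$, polarized by $\pm\w_1^a$.  So Theorem \ref{T:construction} applies.

\subsection{Proof of Theorem \ref{T:profinite}.  Step 3: $\Gamma_-$ is not virtually K\"ahler}

For a hermitian matrix $M$, write $b_M(x,y) = \Tr_{E/\bQ}(i\,\bar y^{\,t}Mx)$.  The radical of $b_M$ is $\ker M$.  The hermitian matrices annihilating a given nonzero vector form a space of dimension $5$ over $\bQ$.  So any nineteen of the $b_j^1$ have no common radical on $U$.  It follows that $R = 0$, and that $P_j = W_j$ for $j \ge 2$.

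Suppose that a subgroup of finite index in $\Gamma_-$ is K\"ahler, and let $J$ be the resulting complex structure on $V_\bR$.  By Theorem \ref{T:obstruction}, $J$ is algebraic and compatible.  As an isometry, it preserves $P_j = W_j$ for each $j \ge 2$, and so preserves the orthogonal complement $U$.

On $U_\bR$, the map $J$ preserves all the forms $b_M(x,y) = b_{\mathrm{Id}}(Mx,y)$.  Since $b_{\mathrm{Id}}$ is nondegenerate, $J$ commutes with every hermitian matrix.  These generate the $\bQ$--algebra of all $2\times2$ matrices over $E$.  Indeed, multiplying $ze_{12} + \bar z e_{21}$ on the left by $e_{11}$ and by $e_{22}$ gives $ze_{12}$ and $\bar z e_{21}$.  Therefore $J|_{U_\bR} \in E_\bR$.  By Lemma \ref{L:CM}(ii) it lies in $K_\bR$, for a CM subfield $K \subset E$.

The field $K(i)$ is CM, and $[E:\bQ(i)] = 5$.  So $K(i)$ is either $\bQ(i)$ or $E$.  But $E$ is not CM, because its subfield $F$ is neither totally real nor totally imaginary.  Hence $K = \bQ(i)$, and $J = \pm i$ on $U_\bR$.  By \eqref{E:trace}, with $a=1$, the signature of $\w_1^1$ is $(4,1)$ or $(1,4)$.  This contradicts Theorem \ref{T:obstruction}(c). \hfill\qed

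\end{document}
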